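\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sg}{\mathfrak s}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[The Lane-Emden problem in domains with holes]{Solutions for the Lane-Emden problem with large exponents in arbitrary domains with holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper is concerned with the Lane-Emden problem
$$-\Delta u=|u|^{p-1}u\ \hbox{in}\ \Omega,\quad u=0\ \hbox{on}\ \partial\Omega,$$
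in a smooth bounded domain $\Omega\subset\R^N$, $N\ge2$, with disconnected boundary. No symmetry of the domain and no smallness of the holes is assumed. We prove that nontrivial solutions exist for all exponents $p$ outside a set of finite measure, however supercritical, and that in generic domains so do positive solutions. As $p\to+\infty$ they concentrate on level hypersurfaces of a harmonic function. If that function has no critical points, as in star-shaped rings and doubly connected planar domains, then for every large $p$ outside a set of Hausdorff dimension zero there are infinitely many solutions, with any prescribed large number of nodal domains.
\end{abstract}

\maketitle

\section{Introduction}

We study how the shape of a smooth bounded domain $\Omega\subset\R^N$, $N\ge2$, governs the solutions of
\begin{equation}\label{eqp}
-\Delta u=|u|^{p-1}u\ \hbox{in}\ \Omega,\qquad u=0\ \hbox{on}\ \partial\Omega,
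\end{equation}
when the exponent $p>1$ is large.

In the plane there is a rich theory under the bound $p\int_\Omega|\nabla u|^2\le C$, which forces concentration at finitely many points. Positive solutions are sums of simple bubbles \cite{EMP,DGIP,Th}. Sign-changing solutions may also form towers \cite{DIP,PR}. Battaglia, Ianni and Pistoia \cite{BIP} asked which other concentration phenomena can occur, in the plane and in higher dimension, and they discovered planar clusters of bubbles. A general bubble tree description was then obtained in \cite{WWWZ}.

If $N\ge3$, large exponents are supercritical, and even the existence of one solution is poorly understood. There is none in star-shaped domains \cite{Po}, while an annulus has radial solutions for every $p$ \cite{KW}. At the critical exponent, nontrivial $\mathbb Z_2$-homology yields a positive solution \cite{BC}. Rabinowitz asked whether topology also suffices above it (see \cite{Br}). Passaseo \cite{Pa} answered in the negative, with domains homotopic to $S^k$, $1\le k\le N-3$.

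These counterexamples leave out the most basic case, a domain with a hole. The existence results known to us all need some special feature: small holes or other singular perturbations of the domain \cite{DFM,DW,MP}, symmetries \cite{WY,CFP,CM}, or thinness \cite{BCGP,PPS}. In the perturbative results the exponent is fixed first, and the domain is then adapted to it. We are thus led to ask:

\begin{center}
\emph{given an arbitrary domain with a hole, is \eqref{eqp} solvable for large exponents?}
\end{center}

We show that it is, except for a very thin set of exponents. The solutions concentrate on hypersurfaces rather than at points. To state the result, assume that
\begin{equation}\label{hole}
\partial\Omega=\Gamma_0\cup\Gamma_1,\qquad\hbox{with $\Gamma_0,\Gamma_1$ closed, disjoint and nonempty.}
\end{equation}
Such a splitting exists if and only if $H_{N-1}(\Omega)\ne0$. Let $h$ be the harmonic function in $\Omega$ with $h=j$ on $\Gamma_j$, and let $w_\infty$ be the triangle wave
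$$w_\infty(\theta):=1-|2\theta-1|\ \hbox{ for }\theta\in[0,1],\qquad w_\infty(\theta+1)=-w_\infty(\theta).$$
An integer $m\ge1$ is \emph{admissible} if $\frac{2j-1}{2m}$, $j=1,\dots,m$, are regular values of $h$. Every domain satisfying \eqref{hole} has infinitely many admissible integers (see Subsection \ref{endA}).

\begin{theorem}\label{A}
Let $\Omega$ satisfy \eqref{hole} and let $m$ be admissible. There is a set $E_m\subset(1,+\infty)$, with
$$|E_m\cap(P,+\infty)|=O(P^{-k})\quad\hbox{as }P\to+\infty,\ \hbox{for every }k,$$
such that for every $p\in(1,+\infty)\setminus E_m$ problem \eqref{eqp} has a classical solution $u_{m,p}$ satisfying
\begin{equation}\label{close}
\|u_{m,p}-w_\infty(mh)\|_\infty\le\frac{2\log p}p,\qquad\|\nabla(u_{m,p}-w_\infty(mh))\|_2\le p^{-1/3}.
\end{equation}
This solution is positive if $m=1$ and changes sign if $m\ge2$.
\end{theorem}

In particular $\int_\Omega|\nabla u_{m,p}|^2\to4m^2\int_\Omega|\nabla h|^2$, and $|u_{m,p}|^{p-1}u_{m,p}$ converges in $H^{-1}$ to a measure with density $\pm4m|\nabla h|$ on the hypersurfaces $\{h=\frac{2j-1}{2m}\}$.

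\begin{corollary}\label{cor}
Let $\Omega\subset\R^N$ be a smooth bounded domain whose boundary has $b+1\ge2$ components.
\begin{itemize}
\item[(i)] For every $n$, problem \eqref{eqp} has at least $n$ pairs of nontrivial solutions for all $p>1$ outside a set of finite measure.
\item[(ii)] For an open and dense set of such domains in the $C^\infty$ topology, \eqref{eqp} has at least $2^b-1$ positive solutions for all $p>1$ outside a set of finite measure.
\end{itemize}
\end{corollary}

Next we fix $p$ and let the number of layers diverge. We call $\Omega$ a \emph{ring} if \eqref{hole} holds and $h$ has no critical points; then every $m$ is admissible. Doubly connected planar domains are rings, being conformal to annuli. So is $D_0\setminus\overline{D_1}$ when $D_1\Subset D_0$ are star-shaped with respect to a point $x_0\in D_1$, by the maximum principle applied to $(x-x_0)\cdot\nabla h$.

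Let $w_p$ be the solution of $w''+|w|^{p-1}w=0$ on $\R$ which is positive in $(0,1)$ and vanishes at $0$ and $1$. Let $h_q$ solve
\begin{equation}\label{hq}
\dv(|\nabla h_q|^{q-2}\nabla h_q)=0\ \hbox{in }\Omega,\qquad h_q=j\ \hbox{on }\Gamma_j,\qquad q:=\frac{2(p+1)}{p-1}.
\end{equation}

\begin{theorem}\label{B}
Let $\Omega\subset\R^N$ be a ring. There are $p_0>1$ and a set $Z$ of Hausdorff dimension zero with the following property. If $p\in(p_0,+\infty)\setminus Z$, then for every large integer $m$ problem \eqref{eqp} has a classical solution $u_m$ with exactly $m$ nodal domains, and
\begin{equation}\label{wkb}
\left\|m^{-\frac2{p-1}}u_m-|\nabla h_q|^{\frac2{p-1}}w_p(mh_q)\right\|_\infty\le m^{-1/2}.
\end{equation}
\end{theorem}

In tubes we can treat any given exponent, the critical one included.

\begin{theorem}\label{C}
Let $p>1$ and let $\Gamma\subset\R^N$ be a smooth closed connected hypersurface. There are $s_0>0$ and a set $Z$ of Hausdorff dimension zero such that, for every $s\in(0,s_0)\setminus Z$, problem \eqref{eqp} in $\Omega=\{\dist(x,\Gamma)<s\}$ has, for every large $m$, a solution with exactly $m$ nodal domains satisfying \eqref{wkb}.
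\end{theorem}

Some comments are in order.

\begin{remark}
To our knowledge, Theorem \ref{A} is the first existence result for large supercritical exponents under a purely topological assumption. Likewise, Theorems \ref{B} and \ref{C} seem to be the first to give infinitely many solutions of the supercritical problem \eqref{eqp} in a fixed domain without symmetry. For $N=2$ the solutions of Theorem \ref{A} have $p\int_\Omega|\nabla u|^2\to+\infty$, so they lie outside the bubbling regime of \cite{BIP,WWWZ}.
\end{remark}

\begin{remark}
The limit $w_\infty(h)$ was found by Grossi \cite{Gr} for the positive radial solution in an annulus. The construction closest to Theorem \ref{A} is due to Kowalczyk, Pistoia and Vaira \cite{KPV}. For the Liouville equation in doubly connected planar domains, they glue a one-dimensional profile to harmonic functions along a curve. We use the same profile and the same limit free boundary problem (see also \cite{KPRV}). Their linear theory rests on a conformal map to an annulus, which is not available here. Theorem \ref{C} should be compared with \cite{PPS}, where one positive solution is found in most thin tubes.
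\end{remark}

\begin{remark}
The exceptional sets come from resonances: eigenvalues of the linearized operator keep crossing zero. Resonances also restrict the results in \cite{DW,KPV,PPS}. We do not know whether solutions exist at the exceptional exponents. We also leave open the existence of a positive solution when $\frac12$ is a critical value of $h$ for every splitting \eqref{hole}.
\end{remark}

We handle the resonances with the strategy of Malchiodi and Montenegro \cite{MM}, also used in \cite{PPS}. One builds approximate solutions of arbitrary order, and shows that small eigenvalues move monotonically with the parameter. The main difficulty here is that the one-dimensional linearized operators have continuous spectrum starting at zero. Displacements of the layers are therefore not localized, and their contribution to the derivative of an eigenvalue has no evident sign. We prove that they are asymptotically absent from the eigenfunctions with small eigenvalue. For Theorem \ref{A} the tool is a version, on the whole of $\Omega$, of the classical Darboux transformation between $\partial_t^2+2\sech^2t$ and $\partial_t^2$. For Theorems \ref{B} and \ref{C}, whose ansatz is a modulated wave in the sense of Whitham \cite{Wh}, we combine Floquet theory with the ellipticity of \eqref{hq}.

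The plan of the paper is the following. Section \ref{S2} introduces the ansatz for Theorem \ref{A}. In Section \ref{S3} we choose its parameters and estimate the error. Section \ref{S4} contains the linear theory, and in Section \ref{S5} we prove Theorem \ref{A} and Corollary \ref{cor}. Section \ref{S6} develops the ansatz and the linear theory for many layers. Theorems \ref{B} and \ref{C} are proved in Section \ref{S7}.

\medskip
\emph{Notations.} Smooth means $C^\infty$, $|E|$ is the outer Lebesgue measure, and $\|\cdot\|_r$ is the $L^r$ norm. The integer $J\ge3$ is the order of the approximation and is chosen last. Constants $c,C>0$ may depend on $J$, but not on the small parameter $\e$.

\section{The ansatz}\label{S2}

In Sections \ref{S2}--\ref{S4} the admissible integer $m$ is fixed and $\e:=1/p$. Dividing $u$ by $p^{1/(p-1)}$, we rewrite \eqref{eqp} as
\begin{equation}\label{eqf}
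\Delta u+f(u)=0\ \hbox{in }\Omega,\qquad u=0\ \hbox{on }\partial\Omega,
\end{equation}
with $f(u):=p|u|^{p-1}u$.

\subsection{The first order term: the layer}
Set $u_\infty:=w_\infty(mh)$. Then $\Sigma:=\{|u_\infty|=1\}$ is a smooth closed hypersurface in $\Omega$, with unit normal $\nu:=\nabla h/|\nabla h|$. The functions $\sg:=u_\infty|_\Sigma$ and $\iota:=\frac12w_\infty'(mh)$ take the values $\pm1$, and are locally constant on $\Sigma$ and on $\Omega\setminus\Sigma$ respectively. A superscript $\pm$ refers to the side towards which $\pm\nu$ points. We have
\begin{equation}\label{iota}
\nabla u_\infty=2m\iota\nabla h,\qquad\sg\iota^\pm=\mp1.
\end{equation}

The parameters of the ansatz are two functions $\rho,\kappa\in C^\infty(\Sigma)$, close to $0$ and to $\kappa_0:=m|\nabla h|$ respectively. Let $S_\rho:=\{y+\rho(y)\nu(y):y\in\Sigma\}$. Let $(r,y)\in(-3r_0,3r_0)\times\Sigma$ be Fermi coordinates around $S_\rho$, where $r$ is the signed distance and $r_0$ is small and fixed. In this collar
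$$\Delta=\partial_r^2+H(r,y)\partial_r+\Delta_r,$$
where $\Delta_r$ acts only on $y$. If $u=\sg(1+\e v(t,y))$ with $t:=r/\e$ and $1+\e v>0$, then
\begin{equation}\label{inner}
\e\sg(\Delta u+f(u))=v_{tt}+\e H(\e t,y)v_t+\e^2\Delta_{\e t}v+(1+\e v)^{1/\e}.
\end{equation}
The limit equation $v_{tt}+e^v=0$ is solved by
$$v_0:=\log V_0,\qquad V_0(t,y):=2\kappa(y)^2\sech^2(\kappa(y)t).$$

\subsection{A refinement of the ansatz: the higher order terms}
As for bubbles in \cite{EMP,BIP}, the profile must be corrected, here to every order. For given $\rho,\kappa$, we insert $v:=\sum_{j=0}^J\e^jv_j$ in \eqref{inner} and cancel the coefficients of $\e,\dots,\e^J$. Let $H_l$ and $\Delta^{(l)}$ be the Taylor coefficients of $H$ and $\Delta_r$ at $r=0$. We obtain
\begin{equation}\label{vj}
\partial_t^2v_j+V_0\big(v_j+\pi_j(v_0,\dots,v_{j-1})\big)+\sum_{i+l=j-1}t^lH_l\partial_tv_i+\sum_{i+l=j-2}t^l\Delta^{(l)}v_i=0,
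\end{equation}
where the $\pi_j$ are polynomials. We solve these ordinary differential equations recursively, with $v_j=\partial_tv_j=0$ at $t=0$ for $j\ge1$.

\begin{lemma}\label{poly}
There are polynomials $P_j^\pm(t,y)$ in $t$, of degree at most $j+1$ and smooth in $y$, such that every derivative of $v_j-P_j^\pm$ is $O(e^{-c|t|})$ as $t\to\pm\infty$. The functions
$$Q^\pm:=1+\sum_{j=0}^J\e^{j+1}P^\pm_j(r/\e,y)$$
are polynomials in $(r,\e)$, and $\Delta Q^\pm=O((|r|+\e)^J)$.
\end{lemma}

\begin{proof}
Consider the smooth functions which, as $t\to\pm\infty$, equal polynomials in $t$ up to remainders all of whose derivatives are $O(e^{-c|t|})$ for every $c<\min\kappa_0$. They form an algebra, closed under $\partial_t$, $\partial_y$ and $\int_0^t$. It contains $v_0$, with $P_0^\pm=\log(8\kappa^2)\mp2\kappa t$. It also contains $V_0$ and the fundamental system $\tanh\kappa t$, $1-\kappa t\tanh\kappa t$ of $\partial_t^2+V_0$. By variation of constants it contains every $v_j$.

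Since $V_0$ decays, the $P_j^\pm$ solve \eqref{vj} with $V_0$ replaced by $0$. The bound on the degree follows by induction. The same equations say that the terms of degree less than $J$ vanish in the Taylor expansion of $\Delta Q^\pm$ in $(r,\e)$.
\end{proof}

If $\rho,\kappa$ depend smoothly on further parameters, these can be treated as additional variables $y$.

\subsection{The final ansatz: the outer harmonic function}
Let $u^{\rm o}$ be harmonic in $\Omega\setminus S_\rho$, equal to zero on $\partial\Omega$, with one-sided traces $\sg Q^\pm|_{r=0}$ on $S_\rho$. The mismatch of the normal derivatives is
$$\mathcal G^\pm(\rho,\kappa,\e):=\partial_r(\sg u^{\rm o}-Q^\pm)|_{r=0^\pm}\in C^\infty(\Sigma).$$
By Schauder theory, $\mathcal G^\pm$ is smooth in $(\rho,\kappa,\e)$ up to $\e=0$. So is $u^{\rm o}$ on each side of $S_\rho$, after a diffeomorphism sending $S_\rho$ to $\Sigma$. Fix a smooth cut-off $\chi(r)$, equal to $1$ for $|r|\le r_0$ and to $0$ for $|r|\ge2r_0$. We define
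\begin{equation}\label{ups}
\Upsilon:=u^{\rm o}+\sg\chi(r)\left(1+\e v(r/\e,y)-Q^\pm-r\mathcal G^\pm\right),
\end{equation}
where $\pm$ is the sign of $r$. For $|r|\le r_0$ this reads
\begin{equation}\label{upsin}
\sg\Upsilon=1+\e v+d^\pm,\qquad d^\pm:=\sg u^{\rm o}-Q^\pm-r\mathcal G^\pm.
\end{equation}
Since $d^\pm=\partial_rd^\pm=0$ at $r=0$, we have $\Upsilon\in W^{2,\infty}(\Omega)\cap H^1_0(\Omega)$.

The function $u=\Upsilon+\phi$ solves \eqref{eqf} if and only if $\phi$ vanishes on $\partial\Omega$ and $\mathscr E+\mathscr L\phi+\mathscr N(\phi)=0$, where
\begin{equation}\label{eln}
\begin{gathered}
\mathscr E:=\Delta\Upsilon+f(\Upsilon),\qquad\mathscr L:=\Delta+V,\qquad V:=f'(\Upsilon),\\
\mathscr N(\phi):=f(\Upsilon+\phi)-f(\Upsilon)-V\phi.
\end{gathered}
\end{equation}

\section{The choice of the parameters and the size of the error}\label{S3}

\subsection{The choice of $\rho$ and $\kappa$}

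\begin{lemma}\label{param}
There are $\rho_j,\kappa_j\in C^\infty(\Sigma)$ such that, if $\rho=\sum_{j=1}^J\e^j\rho_j$ and $\kappa=\sum_{j=0}^J\e^j\kappa_j$, then $\mathcal G^\pm(\rho,\kappa,\e)=O(\e^{J+1})$ in every $C^k(\Sigma)$.
\end{lemma}

\begin{proof}
At $\e=0$ we have $Q^\pm=1\mp2\kappa r+O(r^2)$. If also $\rho=0$, then $u^{\rm o}=u_\infty$, so \eqref{iota} gives $\mathcal G^\pm(0,\kappa_0,0)=0$.

We differentiate at this point in a direction $(\dot\rho,\dot\kappa)$. The variation of $u^{\rm o}$ is harmonic off $\Sigma$, with traces $-\dot\rho\,\partial_\nu u_\infty^\pm$. Hence it equals $2m\iota\eta$, where $\eta$ is continuous, harmonic off $\Sigma$, zero on $\partial\Omega$, and $\eta=-|\nabla h|\dot\rho$ on $\Sigma$. The variation of the normal is orthogonal to $\nabla h$, so
$$D\mathcal G^\pm(\dot\rho,\dot\kappa)=\mp2m\left(\partial_\nu\eta^\pm+\dot\rho\,\nabla^2h(\nu,\nu)\right)\pm2\dot\kappa.$$
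This map is onto $C^\infty(\Sigma)^2$. Indeed, given $g^\pm$, let $\eta\in H^1_0(\Omega)$ be the single layer potential with $-2m(\partial_\nu\eta^+-\partial_\nu\eta^-)=g^++g^-$. It is smooth up to $\Sigma$ on both sides. Take $\dot\rho=-\eta/|\nabla h|$, and then solve $D\mathcal G^+=g^+$ for $\dot\kappa$.

Adding $\e^j(\rho_j,\kappa_j)$ to the parameters changes $\mathcal G$ by $\e^jD\mathcal G(\rho_j,\kappa_j)+O(\e^{j+1})$. So the Taylor coefficients of $\mathcal G$ can be cancelled one after another.
\end{proof}

From now on $\rho,\kappa$ are chosen in this way. By \eqref{upsin}, $\Upsilon$ is jointly $C^1$ in $(x,\e)$ for $\e>0$.

\subsection{Estimates for the ansatz}
Put
$$\omega(x):=e^{-c_0\dist(x,\Sigma)/\e},\qquad D:=\{|t|\le\log^2p\}.$$
Here $c_0>0$ is so small that $V_0$ and the remainders in Lemma \ref{poly} are $O(\omega^2)$, together with their derivatives in $(t,y)$. In the collar, $\omega$ is comparable to $e^{-c_0|t|}$. Outside $D$ it is smaller than any power of $\e$.

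\begin{lemma}\label{est}
If $c_0$ is small enough, the following hold.
\begin{itemize}
\item[(a)] $|\Upsilon-u_\infty|\le C\e$, $|\nabla(\Upsilon-u_\infty)|\le C(\e+\omega)$, and $\Upsilon\to u_\infty$ in $C^2_{\rm loc}(\overline\Omega\setminus\Sigma)$.
\item[(b)] $\nabla^2\Upsilon=O(\omega/\e)\,\nabla r\otimes\nabla r+O(1)$ almost everywhere in the collar.
\item[(c)] $|\Upsilon|^{p-2}\le C\omega^2$.
\item[(d)] The Taylor expansion of $d^\pm$ in $(r,\e)$ has no terms of degree less than $J+2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $1+\e v-Q^\pm=\sum_j\e^{j+1}(v_j-P_j^\pm)(r/\e,y)$. So (a) and (b) follow from Lemma \ref{poly} and the smooth dependence of $u^{\rm o}$ and $S_\rho$ on $\e$. By (a), $|\Upsilon|\le1+C\e-c\dist(x,\Sigma)$, which gives (c).

The functions $d^\pm$ are smooth for $\pm r\ge0$, $\e\ge0$. Lemmas \ref{poly} and \ref{param} give $\Delta d^\pm=O((|r|+\e)^J)$. Suppose that the first nonzero homogeneous term of $d^\pm$ had degree at most $J+1$. It would be annihilated by $\partial_r^2$ and have zero Cauchy data at $r=0$, which is impossible.
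\end{proof}

\subsection{The size of the error}

\begin{proposition}\label{error}
We have $\|\mathscr E\|_\infty\le C\e^{J-1}$.
\end{proposition}

\begin{proof}
In $D$, Taylor's formula and \eqref{vj} show that the right-hand side of \eqref{inner} is $O(\e^{J+1}\log^Cp)$. By Lemma \ref{est}(d), both $d^\pm/\e$ and $\e\Delta d^\pm$ have this size there. Hence $\mathscr E=O(\e^J\log^Cp)$ in $D$.

Outside $D$, the terms $f(\Upsilon)$ and $\Delta(\chi(1+\e v-Q^\pm))$ are smaller than any power of $\e$. Moreover $\Delta u^{\rm o}=0$ and $\Delta(\chi r\mathcal G^\pm)=O(\e^{J+1})$.
\end{proof}

\section{The linear theory}\label{S4}

We prove here that the small Dirichlet eigenvalues of $-\mathscr L$ increase with $\e$.

\begin{proposition}\label{linear}
There is $\delta>0$ such that, for $\e$ small, every $\varphi\in H^1_0(\Omega)$ solving $-\mathscr L\varphi=\mu\varphi$ with $|\mu|\le\delta$ satisfies
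$$-\int_\Omega\partial_\e V\,\varphi^2\ge\int_\Omega\varphi^2.$$
\end{proposition}

The proof is completed in Subsection \ref{endlin}, after three lemmas.

\subsection{The estimate of the potential}

\begin{lemma}\label{pot}
We have $\e^2V=\chi V_0+R$, with $|R|+\e|\nabla R|+\e|\partial_\e R|\le C\e\omega$. Moreover, for a bounded function $\beta(y)$,
\begin{equation}\label{dV}
-\e^3\partial_\e V=\chi\big(2V_0+(t-\beta(y))\partial_tV_0\big)+O(\e\omega).
\end{equation}
Here $\partial_\e$ is taken at fixed $x$.
\end{lemma}

\begin{proof}
Note that $\e^2V=|\Upsilon|^{p-1}$. Also, $\e\partial_\e t=\partial_\e r-t=\beta(y)-t+O(\e|t|)$, where $\beta:=\partial_\e r|_{r=0}$. In $D$, formula \eqref{upsin} and Lemma \ref{est}(d) give $|\Upsilon|^{p-1}=V_0e^{\e g}$, where $g$, $\e\nabla g$ and $\e\partial_\e g$ are bounded by a polynomial in $|t|$. Outside $D$, the functions $V$ and $\chi V_0$ and their first derivatives are $O(p^C\omega^2)=O(\e\omega)$, by Lemma \ref{est}(c). This proves the bound on $R$, and \eqref{dV} follows by differentiation.
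\end{proof}

We shall use the weighted norm
$$\|\zeta\|_*^2:=\frac1\e\int_\Omega\omega\zeta^2.$$
The trace inequality on the hypersurfaces parallel to $\Sigma$ gives
\begin{equation}\label{trace}
\|\zeta\|_*^2\le C\|\zeta\|_2\|\nabla\zeta\|_2\qquad\hbox{for }\zeta\in H^1_0(\Omega).
\end{equation}
In the rest of the section we consider a sequence, whose index we omit, such that
\begin{equation}\label{seq}
\e\to0,\qquad\mu\to0,\qquad-\mathscr L\varphi=\mu\varphi,\qquad\varphi\in H^1_0(\Omega),\qquad\|\varphi\|_*=1.
\end{equation}
Since $V\le C\omega/\e^2$, testing with $\varphi$ gives $\|\nabla\varphi\|_2\le C\e^{-1/2}$.

\subsection{A Darboux transformation}
In the collar we set
$$X:=-\sg\chi\kappa^{-1}\nabla r,\qquad\tau:=-\sg\big(\chi\tanh\kappa t+(1-\chi)\operatorname{sign}r\big).$$
By \eqref{iota} these extend smoothly to $\overline\Omega$, with $X=0$ and $\tau=\iota$ outside the collar. We define
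$$\psi:=\e X\cdot\nabla\varphi+\tau\varphi\in H^1_0(\Omega).$$

\begin{lemma}\label{darboux}
The functions $\psi$ are bounded in $H^1_0(\Omega)$. If $\psi\rightharpoonup\psi_0$ along a subsequence, then $\psi_0$ is harmonic in $\Omega\setminus\Sigma$ and $\iota\varphi\to\psi_0$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
From $(\Delta+\mu)\varphi=-V\varphi$ we get
$$(\Delta+\mu)\psi=\e[\Delta,X\cdot\nabla]\varphi+(2\nabla\tau-\e VX)\cdot\nabla\varphi+(\Delta\tau-\tau V-\e X\cdot\nabla V)\varphi.$$
The leading terms in both parentheses cancel. Indeed, for $|r|\le r_0$, Lemma \ref{pot} shows that both $2\nabla\tau$ and $\e VX$ equal $-2\sg\e^{-1}\kappa\sech^2(\kappa t)\nabla r+O(\omega)$. Up to $O(\omega/\e)$, the functions $\Delta\tau$, $\tau V$ and $\e X\cdot\nabla V$ equal $\sg\e^{-2}\kappa^2\sech^2(\kappa t)\tanh(\kappa t)$ multiplied by $2$, $-2$ and $4$ respectively. For $|r|\ge r_0$ all these terms are $O(\omega)$. So the two parentheses are $O(\omega)$ and $O(\omega/\e)$.

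The commutator is a second order operator with uniformly smooth coefficients. Using $\|\nabla\varphi\|_2\le C\e^{-1/2}$ and $\|\varphi\|_*=1$, we obtain
$$\left|\int_\Omega\nabla\psi\cdot\nabla\zeta-\mu\psi\zeta\right|\le C\sqrt\e\,\|\nabla\zeta\|_2+C\|\zeta\|_*\qquad\hbox{for }\zeta\in H^1_0(\Omega).$$
With $\zeta=\psi$ and \eqref{trace}, this shows that $\psi$ is bounded. With $\zeta\in C_c^\infty(\Omega\setminus\Sigma)$, it shows that $\psi_0$ is harmonic off $\Sigma$. Finally $|\tau-\iota|\le C\omega$, so $\|\psi-\iota\varphi\|_2\le C\sqrt\e$.
\end{proof}

\subsection{The shape of the eigenfunctions}

\begin{lemma}\label{shape}
There are functions $a\in L^2(\Sigma)$, with $c\le\|a\|_{L^2(\Sigma)}\le C$, such that $\|\varphi-\chi\,a(y)\sech\kappa t\|_*\to0$.
\end{lemma}

\begin{proof}
We first show that $\psi_0=0$. Given $b\in C^\infty(\Sigma)$, the vector fields $Y:=\chi(r)b(y)\nabla r$ converge smoothly to a field $Y_0$, equal to $b\nu$ on $\Sigma$. In $H^{-1}(\Omega)$ we have
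$$\mathscr L(Y\cdot\nabla\Upsilon)=Y\cdot\nabla\mathscr E+F,\qquad F:=2\nabla Y:\nabla^2\Upsilon+\Delta Y\cdot\nabla\Upsilon.$$
Testing with $\varphi$, which is bounded in $L^2$, and using Proposition \ref{error}, we find
$$\int_\Omega F\varphi=-\mu\int_\Omega\varphi\,Y\cdot\nabla\Upsilon+\int_\Omega\mathscr E\dv(\varphi Y)\to0.$$
Now $\nabla Y:(\nabla r\otimes\nabla r)=\chi'b$ vanishes for $|r|\le r_0$. By Lemma \ref{est}(a) and (b), $F$ is therefore uniformly bounded, and converges off $\Sigma$ to $2m\iota\Delta(Y_0\cdot\nabla h)$. Hence
$$\int_\Omega\nabla\psi_0\cdot\nabla(Y_0\cdot\nabla h)=0.$$
For a suitable $b$, any given test function differs from $Y_0\cdot\nabla h$ by an element of $H^1_0(\Omega\setminus\Sigma)$. So $\psi_0$ is harmonic in $\Omega$, and $\psi_0=0$. By \eqref{trace}, $\|\psi\|_*\to0$.

For $|r|\le r_0$ the definition of $\psi$ reads $\kappa^{-1}\varphi_t+\tanh(\kappa t)\varphi=-\sg\psi$. With $a:=\varphi|_{t=0}$, it gives
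$$\varphi=a(y)\sech\kappa t-\sg\kappa\int_0^t\frac{\cosh\kappa t'}{\cosh\kappa t}\,\psi(t',y)\,dt'.$$
The kernel is at most $2e^{-\kappa|t-t'|}$, and $|t'|\le|t|$. So the integral operator is bounded on $L^2(e^{-c_0|t|}dt)$, and the last term tends to zero in $\|\cdot\|_*$ on $\{|r|\le r_0\}$. The rest of $\Omega$ gives an exponentially small contribution. The bounds on $a$ follow from $\|\varphi\|_*=1$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}: completed}\label{endlin}
If the proposition were false, its inequality would fail along a sequence as in \eqref{seq}. The function $\partial_tV_0$ is odd in $t$, and an integration by parts gives
\begin{equation}\label{four}
\int_\R(2V_0+t\partial_tV_0)\sech^2\kappa t\,dt=3\kappa^2\int_\R\sech^4\kappa t\,dt=4\kappa.
\end{equation}
The right-hand side of \eqref{dV} is $O(\omega)$, so Lemma \ref{shape} yields
$$-\e^2\int_\Omega\partial_\e V\,\varphi^2=4\int_\Sigma\kappa a^2+o(1)\ge c.$$
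Since $\varphi$ is bounded in $L^2(\Omega)$, this is a contradiction.\qed

\section{Proof of Theorem \ref{A}}\label{S5}

The two lemmas of this section will be used again in Section \ref{S7}, so we state them with a general large parameter $\Lambda$.

\subsection{The nonlinear problem}

\begin{lemma}\label{fixed}
Given $M\ge1$ and $\gamma\in(0,1]$, there is $J=J(M,N,\gamma)$ with the following property. Let $f\in C^1(\R)$ and $\Upsilon\in W^{2,\infty}(\Omega)\cap H^1_0(\Omega)$. In the notation \eqref{eln}, assume that
\begin{gather*}
\|\mathscr E\|_\infty\le C_0\Lambda^{1-J},\qquad\|V\|_\infty\le C_0\Lambda^2,\qquad\|\mathscr L^{-1}\|_{L^2\to L^2}\le C_0\Lambda^M,\\
|f'(\Upsilon+z)-f'(\Upsilon)|\le C_0\Lambda^3|z|^\gamma\quad\hbox{for }|z|\le1/\Lambda.
\end{gather*}
If $\Lambda$ is large in terms of $C_0,M,\gamma,\Omega$, then \eqref{eqf} has a classical solution $\Upsilon+\phi$ with $\|\phi\|_{C^1}\le\Lambda^{-2}$.
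\end{lemma}

\begin{proof}
Let $\mathscr L\phi=g$ with $\phi\in H^1_0(\Omega)$. Elliptic estimates on balls of radius $1/\Lambda$ give $\|\phi\|_\infty\le C(\Lambda^{N/2}\|\phi\|_2+\|g\|_\infty)$. Hence
$$\|\phi\|_{C^1}\le C\|\Delta\phi\|_\infty\le C\Lambda^{M'}\|g\|_\infty,\qquad M':=M+N+2.$$
Take $K:=(M'+4)/\gamma$ and $J\ge M'+K+2$. On the ball of radius $\Lambda^{-K}$ in $C^1(\overline\Omega)$, the map $\phi\mapsto-\mathscr L^{-1}(\mathscr E+\mathscr N(\phi))$ has Lipschitz constant at most $C/\Lambda$. It sends $0$ to a point of norm at most $C\Lambda^{-K-1}$. So it has a fixed point, and the resulting solution is classical by elliptic regularity.
\end{proof}

\subsection{The resonant values of the parameter}

\begin{lemma}\label{cross}
Let $\mathfrak q_s$, for $s$ in an interval $I$, be a $C^1$ family of bounded quadratic forms on the space $H^1_0$ of a fixed compact $N$-manifold with boundary. Assume that $\mathfrak q_s(\varphi)\ge c\|\nabla\varphi\|_2^2-C\Lambda^2\|\varphi\|_2^2$. Assume also that $\partial_s\mathfrak q_s(\varphi)\ge\|\varphi\|_2^2$ for every eigenfunction $\varphi$ with eigenvalue in $[-\delta,\delta]$, where $\Lambda^{-M}\le\delta\le1$. Then the set of $s$ for which $\mathfrak q_s$ has an eigenvalue in $(-\Lambda^{-M},\Lambda^{-M})$ is a union of at most $C\Lambda^N$ intervals, each of length at most $2\Lambda^{-M}$.
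\end{lemma}

\begin{proof}
By the min-max principle the eigenvalues $\mu_j(s)$ are locally Lipschitz. By Weyl's law only those with $j\le C\Lambda^N$ can be less than $1$.

Suppose that $\mu_j$ is differentiable at $s$, and let $s_n\to s$. Along a subsequence, normalized eigenfunctions $\varphi_n$ for $\mu_j(s_n)$ converge weakly in $H^1_0$ to a normalized eigenfunction $\varphi$ for $\mu_j(s)$. The identity
$$(\mu_j(s_n)-\mu_j(s))\langle\varphi_n,\varphi\rangle=(\mathfrak q_{s_n}-\mathfrak q_s)(\varphi_n,\varphi)$$
gives $\mu_j'(s)=\partial_s\mathfrak q_s(\varphi)$. So the truncation of $\mu_j$ at the levels $\pm\Lambda^{-M}$ is nondecreasing, with slope at least $1$ almost everywhere on $\{|\mu_j|<\Lambda^{-M}\}$. This set is thus an interval of length at most $2\Lambda^{-M}$.
\end{proof}

\subsection{Proof of Theorem \ref{A} and Corollary \ref{cor}: completed}\label{endA}
Let $E_m$ be the set of $p>1$ for which there is no solution as in Theorem \ref{A}. Fix $M>N+2$ and take $J=J(M,N,1)$. For large $P$, Proposition \ref{linear} allows us to apply Lemma \ref{cross} to the forms $\int_\Omega|\nabla\varphi|^2-V\varphi^2$, with $s=\e\in[\frac1{2P},\frac1P]$ and $\Lambda=2P$. Thus $\|\mathscr L^{-1}\|_{L^2\to L^2}\le\Lambda^M$ for all $p\in[P,2P]$ outside a set of measure at most $CP^{N+2-M}$.

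For these exponents Lemma \ref{fixed} applies, by Proposition \ref{error} and because $|f''(u)|\le Cp^3$ when $|u|\le1+C\e$. It gives the solution $u=p^{1/(p-1)}(\Upsilon+\phi)$ of \eqref{eqp}. By Lemma \ref{est}(a),
$$\|u-u_\infty\|_\infty\le\frac{\log p+C}p,\qquad\|\nabla(u-u_\infty)\|_2\le Cp^{-1/2}.$$
So \eqref{close} holds for large $p$, and $u$ changes sign if $m\ge2$. If $m=1$, then $u_\infty$ is positive in $\Omega$ and has nonzero normal derivative on $\partial\Omega$. Since $u\to u_\infty$ uniformly, and in $C^1$ near $\partial\Omega$, we get $u>0$.

Hence $|E_m\cap[P,2P]|\le CP^{N+2-M}$ for large $P$. The set $E_m$ does not depend on $M$, so summing over dyadic intervals proves Theorem \ref{A}.

We turn to the corollary. By Hopf's lemma, the critical set of $h$ is a compact subset of $\Omega$. A real analytic function has finitely many critical values on a compact set \cite{SS}. If $m$ is a multiple of $2^l$, then the reduced denominator of $\frac{2j-1}{2m}$ is a multiple of $2^{l+1}$. So, for $l$ large, all multiples of $2^l$ are admissible. Different values of $m$ give different limit energies, and (i) follows.

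For a given splitting \eqref{hole}, the condition that $\frac12$ be a regular value of $h$ is open. It is also dense. Indeed, the domain $\{h<1-a\}$ converges smoothly to $\Omega$ as $a\to0^+$, its potential is $h/(1-a)$, and $\frac{1-a}2$ is a regular value of $h$ for small $a>0$. There are $2^b-1$ unordered splittings. They give distinct limits $1-|2h-1|$, since this function determines the pair $\{h,1-h\}$ by analyticity. This proves (ii).\qed

\section{Solutions with many layers}\label{S6}

In this section $p>1$ and $\Omega$ depend smoothly on a parameter $s$ in a compact interval $I$. We assume that the solution $h_q$ of \eqref{hq} is smooth in $(x,s)$ up to the boundary, and that $\nabla h_q\ne0$ in $\overline\Omega$. All estimates are uniform in $s\in I$.

The small parameter is now $\e:=1/m$. Dividing $u$ by $m^{2/(p-1)}$, we obtain \eqref{eqf} with $f(u):=m^2|u|^{p-1}u$. We keep the notation \eqref{eln}.

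\subsection{The first order term: the periodic profile}
Write $w=w_p$. This function is odd and \emph{antiperiodic}, that is, $w(\theta+1)=-w(\theta)$. Set
$$W:=p|w|^{p-1},\qquad\HH:=-\partial_\theta^2-W.$$
For $k\in[-\pi,\pi]$, let $\HH_k$ be $\HH$ acting on functions with $Y(\theta+1)=-e^{ik}Y(\theta)$. Let $\mathcal C^j$ be the space of antiperiodic $C^j$ functions, and let $\mathcal X:=\{Y\in\mathcal C^3:Y(0)=0\}$.

\begin{lemma}\label{hill}
There is $\lambda_D<0$ such that the first eigenvalue of every $\HH_k$ is at most $\lambda_D$. The second eigenvalue is positive for $k\ne0$. For $k=0$ it is zero and simple, with eigenfunction $w'$. Moreover, $(Y,\lambda)\mapsto\HH Y+\lambda w'$ is an isomorphism from $\mathcal X\times\R$ onto $\mathcal C^1$.
\end{lemma}

\begin{proof}
We use two facts on Hill's equation \cite[Chapters 2 and 3]{Ea}. The antiperiodic eigenfunctions with exactly one zero in $[0,1)$ are those of the first two antiperiodic eigenvalues, and these two lie strictly below the third. Furthermore, the first eigenvalue of $\HH_k$ has its maximum at $k=0$, and the second has its strict minimum there.

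The first Dirichlet eigenvalue $\lambda_D$ of $\HH$ on $(0,1)$ is negative, because $\HH w=(1-p)w^p$ there. Its eigenfunction is symmetric about $\frac12$, so it extends to an antiperiodic eigenfunction with one zero in $[0,1)$. The function $w'$ also has one zero in $[0,1)$, and $\HH w'=0$. So $\lambda_D<0$ are the first two eigenvalues of $\HH_0$, which proves the spectral statements.

By the Fredholm alternative and $w'(0)\ne0$, the equation $\HH Y+\lambda w'=g\in\mathcal C^1$ has a unique solution with $Y\in\mathcal C^2$ and $Y(0)=0$. Since $Y$ vanishes at the zeros of $w$, we have $WY\in\mathcal C^1$. Hence $Y\in\mathcal X$.
\end{proof}

The condition $Y(0)=0$ also compensates for the lack of smoothness of the power at zero. Indeed, with $\varsigma:=\sin\pi\theta$, the map
$$(U,p)\mapsto|U|^{p-1}U=|\varsigma|^{p-1}\varsigma\,(U/\varsigma)^p$$
is smooth from $\{U\in\mathcal X:\min U/\varsigma>0\}\times(1,+\infty)$ to $\mathcal C^1$. By the implicit function theorem, $w_p\in\mathcal X$ is smooth in $p$; the multiplier $\lambda$ vanishes, as one sees by testing the equation with $U'$.

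\subsection{The choice of the phase and the size of the error}
Let $\sigma\in C^\infty(\overline\Omega)$ be close to $h_q$, with $\sigma=j$ on $\Gamma_j$. Set $\kappa:=|\nabla\sigma|$ and $A:=\kappa^{2/(p-1)}$. Our ansatz is
$$\Upsilon(x):=U(\sigma(x)/\e,x),\qquad U(\theta,x):=A(x)w(\theta)+\sum_{j=1}^J\e^jU_j(\theta,x),\qquad U_j(\cdot,x)\in\mathcal X.$$
It vanishes on $\partial\Omega$, because $m$ is an integer. The function $\e^2\mathscr E$ is the value at $\theta=\sigma/\e$ of
$$\mathcal F:=\kappa^2U_{\theta\theta}+|U|^{p-1}U+\e(2\nabla\sigma\cdot\nabla_xU_\theta+\Delta\sigma\,U_\theta)+\e^2\Delta_xU.$$
We have $\mathcal F=0$ at $\e=0$. The coefficient of $\e^j$ in $\mathcal F$ is $-\kappa^2\HH U_j$ plus an element of $\mathcal C^1$ determined by the previous terms. By Lemma \ref{hill} there are unique $U_j$ and $\lambda_j[\sigma]\in C^\infty(\overline\Omega)$ such that
$$\mathcal F=\sum_{j=1}^J\e^j\lambda_j[\sigma]\,w'+O(\e^{J+1})\quad\hbox{in }\mathcal C^1.$$
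They are smooth functions of $p$ and of finitely many derivatives of $\sigma$. At the first order we find
$$U_1=0,\qquad\lambda_1[\sigma]=2\nabla\sigma\cdot\nabla A+A\Delta\sigma=A^{-1}\dv(|\nabla\sigma|^{q-2}\nabla\sigma).$$
At the second order, $-\kappa^2\HH U_2+w\Delta A=\lambda_2w'$. Testing with $w'$ gives $\lambda_2=0$.

Now $\lambda_1[h_q]=0$. The linearization $\mathcal A:=D\lambda_1[h_q]$ is uniformly elliptic and has no term of order zero, so its Dirichlet problem is uniquely solvable. As at the end of the proof of Lemma \ref{param}, we find
$$\sigma=h_q+\sum_{j=2}^J\e^j\sigma_j,\qquad\sigma_j|_{\partial\Omega}=0,$$
smooth in $s$, such that $\sum_j\e^j\lambda_j[\sigma]=O(\e^{J+1})$. With this choice,
\begin{equation}\label{errB}
\mathscr E=O(\e^{J-1}),\qquad\mathscr L\big(U_\theta(\sigma/\e,x)\big)=O(\e^{J-1}),\qquad\e^2V=\kappa^2W(\sigma/\e)(1+O(\e^2)).
\end{equation}
The second estimate is the bound on $\partial_\theta\mathcal F$. The third holds because $U_1=0$.

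\subsection{The linear theory}
The flow of $\nabla\sigma/\kappa^2$ identifies $\overline\Omega$ with the fixed manifold $\mathcal M:=[0,1]\times\Gamma_0$, with coordinates $(\sigma,y)$. In particular, $\Gamma_0$ is connected. Let $d$ denote the differential in $y$, and fix a smooth measure $dy$ on $\Gamma_0$. Then
$$|\nabla\varphi|^2=\kappa^2\big(\varphi_\sigma^2+G(d\varphi,d\varphi)\big),\qquad\kappa^2dx=\varrho^2\,d\sigma\,dy.$$
The positive tensor $G$ and the positive function $\varrho$ are smooth in $(\sigma,y,s,\e)$ up to $\e=0$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and the norm of $L^2(d\sigma\,dy)$.

Put $\Phi:=\varrho\varphi$ and $\mathfrak q_s(\Phi):=\int_\Omega|\nabla\varphi|^2-V\varphi^2$. Integrating by parts and using \eqref{errB}, we get
\begin{equation}\label{form}
\e^2\mathfrak q_s(\Phi)=\langle\HH\Phi,\Phi\rangle+\e^2\langle Gd\Phi,d\Phi\rangle+\e^2\langle b\Phi,\Phi\rangle.
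\end{equation}
Here $\HH$ acts on the variable $\theta=m\sigma\in(0,m)$, with Dirichlet conditions. Both $b$ and $\partial_sb$ are uniformly bounded, because $\theta$ does not depend on $s$ in these coordinates.

We extend functions of $\theta$ to be odd and $2m$-periodic. On $2m$-periodic functions, $\HH$ is the orthogonal sum of the $\HH_k$ with $k\in\frac\pi m\mathbb Z\cap(-\pi,\pi]$. So its spectrum avoids $(\lambda_D,0)$. Let $\Pi$ be its negative spectral projection, which commutes with $d$. Put $\Phi^-:=\Pi\Phi$ and $\Phi^+:=\Phi-\Phi^-$.

\begin{proposition}\label{linB}
Consider a sequence along which $m\to+\infty$, $s\in I$, and $\Phi$ is an eigenfunction of $\mathfrak q_s$ with $\|\Phi\|=1$ and eigenvalue $\mu\to0$. Then $\|\Phi^+\|\to0$, and
\begin{equation}\label{tang}
|\lambda_D|+o(1)\le\e^2\langle Gd\Phi,d\Phi\rangle\le\max W+o(1).
\end{equation}
\end{proposition}

\begin{proof}
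The upper bound follows from \eqref{form}. In particular $\e\|d\Phi\|\le C$.

\emph{Step 1: $\Phi^+$ has small energy.} We have $[\HH,G]=-2\e G_\sigma\partial_\theta-\e^2G_{\sigma\sigma}$. The projection $\Pi$ is the integral of the resolvent along a contour which stays at a fixed distance from the spectrum. Hence $[\Pi,G]=O(\e)$ on $L^2$, and $\e^2\langle Gd\Phi^-,d\Phi^+\rangle=O(\e)$. Testing the eigenvalue equation with $\Phi^+$ gives
\begin{equation}\label{plus}
\langle\HH\Phi^+,\Phi^+\rangle+\e^2\langle Gd\Phi^+,d\Phi^+\rangle=O(\e),
\end{equation}
where both terms are nonnegative.

\emph{Step 2: $\Phi^+$ is a slow modulation of $w'$.} Let $\Phi^0$ be the spectral component of $\Phi^+$ for $\HH$ in $[0,\sqrt\e]$. By \eqref{plus}, $\|\Phi^+-\Phi^0\|\to0$. By Lemma \ref{hill} and continuity in $(k,p)$,
$$\Phi^0=\sum_kc_k(y)e^{ik\theta}Y_k(\theta),\qquad\max_k\left(|k|+\|Y_k-w'\|_{L^2(0,1)}\right)\to0,$$
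where the $Y_k$ are antiperiodic. Let $g:=\Re\sum_kc_ke^{ik\theta}$. Terms with different $k$ are orthogonal, so
$$\|\Phi^0-gw'\|\to0,\qquad\|g\|\le C,\qquad\|g_\theta\|\to0,\qquad\|dg\|\le C\|d\Phi^+\|.$$
Together with \eqref{plus}, this gives $\e\|g\|_{H^1(\mathcal M)}\to0$.

\emph{Step 3: $\Phi$ is almost orthogonal to slow modulations.} Let $\psi$ solve $\mathcal A\psi=\kappa^2g/\varrho$ in $\Omega$, with $\psi=0$ on $\partial\Omega$. Then $\|\psi\|_{H^2}\le C$ and $\e\|\psi\|_{H^3}\to0$. Let
$$B:=\frac{2A}{(p-1)\kappa^2}\nabla\sigma\cdot\nabla\psi,\qquad\xi:=\psi\,U_\theta(\sigma/\e,x)+\e B\,w(\sigma/\e)\in H^2(\Omega)\cap H^1_0(\Omega).$$
Thus $B$ is the variation of $A$ when $\sigma$ varies in the direction $\psi$. We use \eqref{errB} and $w''+Ww=(1-p)w''$. Up to errors of size $O(\e\|\psi\|_{H^3})$ in $L^2$, we have
\begin{align*}
\mathscr L(\psi U_\theta)&=2\e^{-1}A(\nabla\sigma\cdot\nabla\psi)\,w''+(2\nabla\psi\cdot\nabla A+A\Delta\psi)\,w',\\
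\mathscr L(\e Bw)&=(1-p)\e^{-1}\kappa^2B\,w''+(2\nabla\sigma\cdot\nabla B+B\Delta\sigma)\,w'.
\end{align*}
The terms in $w''$ cancel. The others add up to $(D\lambda_1[\sigma]\psi)w'$, and $D\lambda_1[\sigma]=\mathcal A+O(\e^2)$. Since $-\mathscr L\varphi=\mu\kappa^2\varphi$, we obtain
$$\langle\Phi,gw'\rangle=\int_\Omega\varphi\,(\mathcal A\psi)\,w'=\int_\Omega\varphi\,\mathscr L\xi+o(1)=-\mu\int_\Omega\kappa^2\varphi\,\xi+o(1)\to0.$$

By Steps 2 and 3, $\|\Phi^+\|^2=\langle\Phi,\Phi^+\rangle\to0$. Finally, \eqref{form} and \eqref{plus} give
$$\e^2\langle Gd\Phi,d\Phi\rangle=-\langle\HH\Phi^-,\Phi^-\rangle+o(1)\ge|\lambda_D|+o(1).\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}\label{S7}

\subsection{A criterion for existence}

\begin{lemma}\label{crit}
In the setting of Section \ref{S6}, assume that $\liminf\e^2\partial_s\mathfrak q_s(\Phi)>0$ for every $J$ and every sequence as in Proposition \ref{linB}. Then, for all $s\in I$ outside a set of Hausdorff dimension zero and all large $m$, problem \eqref{eqp} has a solution with exactly $m$ nodal domains satisfying \eqref{wkb}.
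\end{lemma}

\begin{proof}
Let $Z_m$ be the set of $s\in I$ for which there is no such solution. Fix $M$, and take $J=J(M,N,\gamma)$ with $\gamma:=\min\{1,\min_Ip-1\}$. Arguing by contradiction, we see that the hypotheses of Lemma \ref{cross} hold with $\Lambda=m$, for some $\delta>0$ and all large $m$. So $\|\mathscr L^{-1}\|_{L^2\to L^2}\le Cm^M$ for all $s$ outside at most $Cm^N$ intervals of length $2m^{-M}$.

For these $s$, Lemma \ref{fixed} and \eqref{errB} give a solution $m^{2/(p-1)}(\Upsilon+\phi)$ of \eqref{eqp}. It satisfies \eqref{wkb}, since $m\sigma=mh_q+O(1/m)$. For each $y$, the function $\theta\mapsto(\Upsilon+\phi)/A$ vanishes at $0$ and $m$, and is $O(\e)$-close to $w$ in $C^1([0,m])$. So it has exactly $m-1$ interior zeros, all simple. The interior nodal set thus consists of $m-1$ disjoint graphs over the connected manifold $\Gamma_0$, and there are exactly $m$ nodal domains.

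Hence, for large $m$, the set $Z_m$ is covered by $Cm^N$ intervals of length $2m^{-M}$. The Hausdorff dimension of $\limsup_mZ_m$ is therefore at most $(N+1)/M$, and $M$ is arbitrary.
\end{proof}

\subsection{The periodic profile for large exponents}

\begin{lemma}\label{largep}
There is $p_1$ such that, for all $p\ge p_1$ and all $m$, we have $\max W\le3p^2$ and $\langle\partial_pW\,\Phi^-,\Phi^-\rangle\ge p\|\Phi^-\|^2$ for every $\Phi^-$ in the range of $\Pi$.
\end{lemma}

\begin{proof}
Let $v$ solve $v''+2(1+v/p)^p=0$ with $v(0)=v'(0)=0$, on the interval $|t|<T/2$ where $v>-p$. Conservation of energy gives $|v'|\le2$ and
$$T=\sqrt{\tfrac p{p+1}}\;\mathrm B\left(\tfrac1{p+1},\tfrac12\right),$$
where $\mathrm B$ is Euler's Beta function. So $T/p\to1$ and $\partial_pT\to1$. By scaling, for $\theta\in(0,1)$,
$$W(\theta)=T^2\mathcal V_p(t),\qquad t=T(\theta-\tfrac12),\qquad\mathcal V_p:=2(1+v/p)^{p-1}.$$
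In particular $\max W=2T^2\le3p^2$.

The function $v$ is concave and tends locally in $C^1$ to $-2\log\cosh t$. Hence $v\le C-|t|$, and $(1+v/p)^{p-2}\le Ce^{-|t|/2}$. It follows that $\mathcal V_p\to\mathcal V:=2\sech^2t$ and $t\mathcal V_p'\to t\mathcal V'$ uniformly. For $j=0,1$, the derivative of $(1+v/p)^{p-j}$ with respect to $p$ at fixed $v$ is bounded by
$$p^{-2}(v^2+|v|)(1+v/p)^{p-2}\le Cp^{-2}e^{-|t|/3}.$$
Thus $(\partial_t^2+\mathcal V_p)\partial_pv=O(p^{-2}e^{-|t|/3})$, with zero Cauchy data. Gronwall's lemma gives $|\partial_pv|\le Cp^{-2}(1+|t|)$, and so $|\partial_p\mathcal V_p|\le Cp^{-2}$. Therefore
\begin{equation}\label{dW}
p^{-1}\partial_pW=2\mathcal V+t\mathcal V'+o(1)\quad\hbox{uniformly in }|t|<T/2.
\end{equation}

Let $e_k$ be the first eigenfunction of $\HH_k$, written in the variable $t$ and normalized in $L^2(-T/2,T/2)$. It minimizes $\int|e'|^2-\mathcal V_p|e|^2$ under its boundary condition. Testing with a truncation of $\sech t$ shows that the minimum is at most $-1+o(1)$. As $p\to+\infty$, with arbitrary $k$, any local weak limit of $e_k$ thus has norm at most $1$ and energy at most $-1$. The bottom of the spectrum of $-\partial_t^2-\mathcal V$ is the simple eigenvalue $-1$. So the limit is $\sech t/\sqrt2$ up to a phase, and the convergence is strong in $L^2$.

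By \eqref{dW} and \eqref{four}, $p^{-1}\int\partial_pW|e_k|^2\,dt\to2$ uniformly in $k$. Multiplication by the $1$-periodic function $\partial_pW$ does not couple different values of $k$, so the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{B}: completed}
By assumption and Hopf's lemma, $\nabla h\ne0$ in $\overline\Omega$. The implicit function theorem and Schauder estimates then show that, for $q$ near $2$, the function $h_q$ is smooth in $(x,q)$ and has no critical points. At $\e=0$ the tensor $G$ is determined by $h_q$, and $dq/dp=-4/(p-1)^2$. Hence, for large $p$,
$$\pm\partial_pG\le C_\Omega\,p^{-2}G\qquad\hbox{at }\e=0,$$
where $C_\Omega$ depends only on $\Omega$.

Take $p_0\ge\max\{p_1,3C_\Omega+1\}$ large, and let $p$ vary in a compact subinterval of $(p_0,+\infty)$. We differentiate \eqref{form} and apply Proposition \ref{linB} and Lemma \ref{largep}:
$$\e^2\partial_p\mathfrak q(\Phi)=-\langle\partial_pW\,\Phi,\Phi\rangle+\e^2\langle\partial_pG\,d\Phi,d\Phi\rangle+O(\e^2)\le-p+3C_\Omega+o(1)\le-1+o(1).$$
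So Lemma \ref{crit} applies with $s=-p$. A countable union of sets of dimension zero has dimension zero, and the theorem follows.\qed

\subsection{Proof of Theorem \ref{C}: completed}
Parametrize the tube by $(z,y)\mapsto y+s(2z-1)\nu(y)$, where $(z,y)\in[0,1]\times\Gamma$ and $\nu$ is a unit normal to $\Gamma$. The Euclidean metric divided by $4s^2$ is
$$g_s=dz^2+(2s)^{-2}\gamma_{s(2z-1)},$$
where $\gamma_r$ is the metric of the parallel hypersurface at distance $r$. This rescaling changes neither $h_q$ nor $G$. The metrics $g_s$ have uniformly bounded geometry as $s\to0$, and all norms below refer to them. In every $C^k$ norm,
\begin{equation}\label{gs}
s\partial_sg_s=-2(g_s-dz^2)+O(s).
\end{equation}

The $q$-Laplacian of the function $z$ is $2sH(s(2z-1),y)$, where $H$ is the mean curvature of the parallel hypersurfaces. It is $O(s)$, and remains so after applying $s\partial_s$. The linearization at $z$ is $(q-1)\partial_z^2+O(s)\partial_z$ plus the tangential Laplacian. By the barrier $z(1-z)$ and Schauder estimates, its Dirichlet problem is uniformly invertible in H\"older spaces. The implicit function theorem, followed by differentiation of the equation in $s$, gives
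$$h_q-z=O(s),\qquad s\partial_sh_q=O(s)\qquad\hbox{in }C^4.$$
In particular, the assumptions of Section \ref{S6} hold on compact subintervals of $(0,s_0)$, for $s_0$ small.

The field $\nabla h_q/|\nabla h_q|^2$ equals $\partial_z+O(s)$, and its derivative $s\partial_s$ is $O(s)$, both in $C^3$. Let $\Psi_s$ be the coordinate map defined by its flow. Then $(s\partial_s\Psi_s)\circ\Psi_s^{-1}=O(s)$ in $C^1$. So \eqref{gs} also holds, in $C^0$, for the metric $\Psi_s^*g_s=\kappa^{-2}(d\sigma^2+G^{-1})$, with $d\sigma$ in place of $dz$. Here $\kappa=1+O(s)$ is computed in the rescaled metric. The normal component of this identity gives $s\partial_s\kappa=O(s)$. The tangential component then gives $s\partial_sG\ge G$ at $\e=0$, if $s_0$ is small.

Since $p$ is now fixed, \eqref{form} and \eqref{tang} yield
$$\e^2\partial_s\mathfrak q_s(\Phi)=\e^2\langle\partial_sG\,d\Phi,d\Phi\rangle+O(\e^2)\ge\frac{|\lambda_D|}s+o(1).$$
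Lemma \ref{crit}, applied on countably many compact subintervals of $(0,s_0)$, proves the theorem.\qed

\end{document}
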